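\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CP{\mathbb{CP}}
\newcommand\KK{\mathbb{K}}
\newcommand\DD{\mathbb{D}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
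\newcommand\cV{\mathcal{V}}
\newcommand\sT{\mathscr{T}}
\newcommand\bH{\mathbf{H}}
\newcommand\bS{\mathbf{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\HH}{HH}

\title{Tamarkin categories and equivariant symplectic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hochschild homology of the Tamarkin category of an open subset of a cotangent bundle carries an action filtration and a circle action. We show that its dual is the filtered symplectic chain complex of the subset, equivariantly and over the integers. This proves a conjecture of Li and Zhang, with no hypothesis on the subset, and gives a sheaf-theoretic formula for the Gutt--Hutchings capacities.
\end{abstract}

\setcounter{tocdepth}{2}
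{\small\tableofcontents}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$. For a Hamiltonian $H$ on $T^*M$, write $CF^{<b}(H)$ for the Floer complex generated by the $1$-periodic orbits of action below $b$. Following \cite{FH,Vit}, one attaches to a compact set $K$ and to an open set $U$ the complexes
\begin{equation}\label{eq:SC}
SC^{<b}(K):=\varinjlim_{H|_K<0}CF^{<b}(H),\qquad
SC_L(U):=\varprojlim_{K\subseteq U}\ \varprojlim_{\substack{a\to-\infty\\ b\downarrow L}}SC^{<b}(K)/SC^{<a}(K).
\end{equation}
If $\overline U$ is a Liouville domain and $L>0$ is not in its action spectrum, then $H_{n-*}SC_L(U)$ is the filtered symplectic cohomology $SH^*_{(-\infty,L)}(\overline U)$. The circle acts on these complexes by rotating loops. Much of their quantitative content is visible only through this action; it is needed, for instance, to define the Gutt--Hutchings capacities $c_k^{GH}$ \cite{GH}.

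Microlocal sheaf theory provides a second invariant. The Tamarkin category $\sT(U)$ is the quotient of $\Sh(M\times\RR)$ by the sheaves with no positive microsupport over $U$ \cite{Tam}. Kuo, Shende and Zhang \cite{KSZ} showed that it is dualizable over $\sT:=\sT(\mathrm{point})\subseteq\Sh(\RR)$. Its Hochschild homology $\Tr(1_{\sT(U)})$ is thus a sheaf on $\RR$, whose stalks we may dualize:
\[
C_L(U):=\Hom(\Tr(1_{\sT(U)})_L,\Bbbk).
\]
Up to a shift, this is the Chiu--Tamarkin complex \cite{Chiu,Zh}. For oriented $M$ one has $H_{n-*}C_L(U)=\HH^*_{\sT}(\sT(U),(-\infty,L])$ \cite[\S 7]{KSZ}. The main theorem of \cite{KSZ} identifies this group with $SH^*_{(-\infty,L)}(\overline U)$, over a field, when $U$ is bounded and $\partial U$ is of restricted contact type.

The trace of an identity functor also carries a circle action \cite{HSS}, which for $\sT(U)$ was studied in \cite{Zh,LZ1}. The isomorphism of \cite{KSZ} is assembled from long exact sequences and does not see this action. Li and Zhang \cite[\S 1.2.1]{LZ2} conjecture that, if $M$ is spin and $\partial U$ is nondegenerate of restricted contact type, then the homotopy fixed points of the two complexes are isomorphic as $\QQ[[u]]$-modules, compatibly with the units. We prove the conjecture and remove its hypotheses.

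\begin{theorem}\label{thm:main}
Let $\Bbbk$ be a commutative ring of finite global dimension, such as $\ZZ$ or a field. For every open set $U\subseteq T^*M$ and every $L\in\RR$, there is an equivalence
\[
SC_L(U)\simeq C_L(U)
\]
of complexes of $\Bbbk$-modules with $S^1$-action, natural in $U$ and $L$. If $M$ is oriented and $L\ge0$, it preserves the units.
\end{theorem}

Here Floer complexes are graded and oriented using the cotangent fibres (\S\ref{sec:floer}). For spin $M$ this is the usual convention. In general it involves a twist, which is already necessary for disk bundles \cite{Kr,Ab}. The theorem also covers bounded subsets of $T^*N$ for noncompact $N$, such as $N=\RR^n$: the category $\sT(U)$ depends only on a neighborhood of the projection of $\overline U$, which we may embed in a closed manifold.

\vspace{2mm}
We do not define the equivalence by counting holomorphic curves. Instead we show that a few formal properties determine both sides. Floer theory and sheaf theory each give a functor from Hamiltonians to complexes. This functor changes only when an orbit crosses action zero, and two different orbits cross independently. We prove that these properties, with a normalization, characterize it, and we obtain a formula for it. For fibrewise convex $H$, write $S_H$ for the Lagrangian action on the free loop space $\cL M$.

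\begin{theorem}\label{thm:formula}
Let $H$ be a Hamiltonian, quadratic at infinity as in \S\ref{sec:axioms}, with no orbit of action zero, and let $\cK_H$ be its sheaf quantization (\S\ref{sec:sheaves}). There are equivalences, coherently compatible with continuation maps and with rotation of time,
\[
CF^{<0}(H)\ \simeq\ \Hom(\Tr(\cK_H^{-1})_0,\Bbbk)\ \simeq\ \varprojlim_{H'>H,\ H'\ \mathrm{convex}}C_*(\{S_{H'}<0\};\Bbbk).
\]
\end{theorem}

For convex $H$ this is a filtered equivariant form of Viterbo's theorem \cite{Vit,AS,Ab}; see also \cite{Irie} for fibrewise convex sets, and \cite{Zh} for the sheaf side on disk bundles. Deformations whose critical values avoid a given level were used to compare Floer theory with generating functions in \cite{MO}. The passage to a family of convex problems is akin to Clarke duality \cite{AK}. We use the formal results of \cite{KSZ}, but neither its main theorem nor the comparison theorem of \cite{GV} on which that rests.

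\vspace{2mm}
Let us turn to capacities, and take $\Bbbk=\QQ$. Let $A_L=H_*(C_L(U)^{hS^1})$, a $\QQ[u]$-module with unit class $\eta_L$. Zhang \cite{Zh} defined capacities $\overline c_k(U)$ by asking when $\eta_L$ is divisible by $u^k$. Li and Zhang \cite{LZ2} introduced a variant $\widehat c_k\le\overline c_k$, and showed that their conjecture implies $\widehat c_k=c_k^{GH}$.

\begin{corollary}\label{cor:cap}
If $M$ is spin and $\overline U\subseteq T^*M$ is a Liouville domain, then for all $k\geq 1$,
\[
\widehat c_k(U)=c_k^{GH}(\overline U)=\inf\{L>0\mid \eta_L\in u^kA_L+(u\text{-torsion})\}.
\]
\end{corollary}

The computations of \cite{LZ2} therefore apply to the Gutt--Hutchings capacities. For example, their counterexample to the product formula for $\widehat c_5$ now refutes \cite[Conjecture 1.9]{GH}.

Li and Zhang prove $\widehat c_k=\overline c_k$ for dynamically convex and for toric domains. They expect this to fail in general, and announce a related example for $k=1$. We show that it fails for every $k$, by an arbitrarily large factor.

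\begin{theorem}\label{thm:example}
Let $n\ge3$ and $0<\epsilon<1$, and consider the smooth star-shaped domain
\[
U_\epsilon=\{\epsilon^{-2}|q\wedge p|^2+\tfrac1{16}(|q|^2+|p|^2)^2<1\}\subseteq\RR^{2n}.
\]
There are constants $B_k$, independent of $\epsilon$, such that $c_k^{GH}(\overline U_\epsilon)\le B_k\epsilon$ and $\overline c_k(U_\epsilon)\ge 2/3$ for all $k\ge1$.
\end{theorem}

We do not compare the pair-of-pants product with the product on Hochschild cohomology, nor do we treat ring spectra as coefficients.

\section{Filtered theories}

Complexes are graded homologically and regarded as objects of the derived $\infty$-category of $\Bbbk$. All limits, colimits and quotients are derived. Fix a metric on $M$. We write $\lambda=p\,dq$, and $z\in S^1=\RR/\ZZ$ for time. An \emph{orbit} means a $1$-periodic orbit. For a loop $x$ in $T^*M$, we put
\[
\ell_x(G)=\int_{S^1}G(z,x(z))\,dz,\qquad \cA_H(x)=\int x^*\lambda-\ell_x(H).
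\]

\subsection{Axioms}\label{sec:axioms}

Let $\cH$ be the affine space of smooth $H:S^1\times T^*M\to\RR$ such that $H-|p|^2/2$ depends only on $z$ outside a compact set. In a family, we require this compact set to be locally uniform. The orbits of action at most $a$ then form a compact set, locally uniformly in families. We call $H$ \emph{regular} if it has no orbit of action zero. This is an open condition, and by Sard's theorem $H+a$ is regular for a dense set of constants $a$.

We call $H$ \emph{convex} if $\partial_p^2H>0$. The Legendre transform then gives a Lagrangian, and so a functional $S_H$ on the space $\cL M$ of smooth loops. This functional decreases as $H$ increases, and attains its minimum. Its critical points correspond to the orbits, with the same action and nullity. We call a convex $H$ \emph{simple} if it has exactly one orbit of action $\le0$, and this orbit is nondegenerate and has negative action.

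The circle acts on $\cH$ by rotating $z$. Let $\bH$ be the topological category of regular Hamiltonians with
\[
\Map(H,H')=\{\theta\in S^1\mid \theta H<H'\},
\]
and with identities formally adjoined. The displayed set is open in $S^1$. The morphisms with $\theta=0$ make the regular Hamiltonians a poset. We write $\bS\subseteq\bH^c\subseteq\bH$ for the full subcategories of simple and of convex Hamiltonians.

\begin{definition}
A \emph{theory} is a functor $\cF$ from $\bH$, or from $\bH^c$, to complexes, such that:
\begin{itemize}
\item[(T1)] If $H$ has no orbit of action $\le0$, then $\cF(H)=0$.
\item[(T2)] If $H+a$ is regular for all $a\in[0,\epsilon]$, then $\cF(H)\to\cF(H+\epsilon)$ is an equivalence.
\item[(T3)] Suppose $H$ has exactly two orbits $x_1,x_2$ of action zero, both nondegenerate. Let $\rho_i\ge0$ be compactly supported, equal to $1$ near the graph of $x_i$ and to $0$ near the graph of the other orbit. Then the square $\cF(H\pm\delta\rho_1\pm\delta\rho_2)$ is cartesian for small $\delta>0$.
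\end{itemize}
A theory is \emph{normalized} if $\cF(H)\simeq\Bbbk$ for all simple $H$, with trivial monodromy around every loop of simple Hamiltonians.
\end{definition}

Let us explain the monodromy, and the use of non-strict inequalities. If $H$ is regular and $H'$ is close to $H$, we have $H-\epsilon<H'<H+\epsilon<H'+2\epsilon$. By (T2), any two consecutive maps compose to an equivalence, so all three are equivalences. Thus $\cF$ has a parallel transport along paths of regular Hamiltonians. Replacing $H$ by $H-\epsilon$ also gives a map $\cF(H)\to\cF(H')$ whenever $H\le H'$. These maps commute with parallel transport, and equal it when the segment from $H$ to $H'$ is regular.

For an autonomous $H$, regular or not, we set $\cF(H)=\varinjlim\cF(H')$, over the category of pairs $(H',\theta)$ with $H'$ regular and $\theta H'<H$. The circle acts on this category, so $\cF(H)$ is a complex with $S^1$-action, functorially in $H$. For regular $H$ this agrees with the previous $\cF(H)$, by (T2) and the following lemma.

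We use the van Kampen theorem in this form \cite[Thm.~A.3.1]{HA}. Let $O_i\subseteq X$ be open sets, increasing over a poset. If for each $x\in X$ the poset $\{i\mid x\in O_i\}$ is weakly contractible, then $X$ is the homotopy colimit of the $O_i$.

\begin{lemma}\label{lem:cofinal}
Let $\mathbf W\subseteq\bH$ be a full subcategory, stable under rotation and under adding sufficiently small constants. A colimit over the pairs $(H',\theta)$ with $H'\in\mathbf W$ and $\theta H'<H$ may be computed over the poset of $H'\in\mathbf W$ with $H'<H$. The dual statement holds for limits.
\end{lemma}
\begin{proof}
By \cite[Thm.~4.1.3.1]{HTT}, we must show for each $H_1\in\mathbf W$ that $\varinjlim_{H'<H}\Map(H_1,H')$ is equivalent to $\{\theta\mid\theta H_1<H\}$. Apart from the identity of $H_1$, the mapping spaces are open subsets of this set. For fixed $\theta$, the poset of $H'$ with $\theta H_1<H'<H$ is cofiltered, since it contains $\theta H_1+\epsilon$ for all small $\epsilon$. So van Kampen applies. Adjoining the identity does not change the colimit, because the poset of $H'$ with $H_1<H'<H$ stays contractible when $H_1$ is adjoined.
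\end{proof}

\subsection{Two perturbations}

We will need to raise a Hamiltonian until it is convex, and to lower a convex one until it is simple, in both cases without disturbing a given loop.

\begin{lemma}\label{lem:above}
For $H\in\cH$, there is a smooth family of functions $\phi_w\ge0$ on $T^*M$, indexed by $w\in T^*M$, such that $\phi_w(w)=0$ and $H+\phi_w$ is convex. The family is independent of $w$ for large $w$, and each $\phi_w$ is constant outside a fixed compact set.
\end{lemma}
\begin{proof}
Suppose $\partial_p^2H\ge-\kappa$ everywhere, and $\partial_p^2H=1$ for $|p|\ge R_0$. Choose a compactly supported radial function $g\ge0$, equal to $(\kappa+1)|p|^2/2$ for $|p|\le R_0$, which then returns to zero so slowly that $\partial_p^2g>-1$. Choose a compactly supported $\beta:T^*M\to[0,1]$ equal to $1$ on the support of $g$.

Choose $1$-forms $\sigma_w$ on $M$, depending smoothly on $w$, whose graphs pass through $w$. We have $|\sigma_w|\le R_1$ for $w$ in the support of $\beta$. Let $k(r)$ be nondecreasing and eventually constant, with $k''>-1$, and equal to $(\kappa+1)r^2/2$ for $r\le R_0+R_1$. Then
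\[
\phi_w(q,p)=\beta(w)\,k(|p-\sigma_w(q)|)+(1-\beta(w))\,g(q,p)
\]
has the required properties.
\end{proof}

For a smooth loop $x$, we write $\phi_x(z,\cdot)=\phi_{x(z)}$. Then $H+\phi_x\in\cH$ is convex, and $\phi_x$ and its differential vanish along $x$.

Next fix $\psi:M\times M\to[0,1]$, equal to the squared distance near the diagonal and positive off the diagonal. Fix a cutoff $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\gamma\in\cL M$ and a large number $R$, put
\[
D_\gamma(z,q,p)=\chi(|p|/R)\,\psi(q,\gamma(z))+1-\chi(|p|/R).
\]

\begin{lemma}\label{lem:below}
Let $(H,\gamma)$ range over a compact family, with $H$ convex. If $C$ is large, and then $R$ is large, we have:
\begin{enumerate}
\item For $0\le c\le C$, the Hamiltonian $H-cD_\gamma$ is convex, and $S_{H-cD_\gamma}(\gamma)=S_H(\gamma)$.
\item The Hamiltonian $H-CD_\gamma$ has at most one orbit of action $\le1$, and any such orbit is nondegenerate.
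\end{enumerate}
\end{lemma}
\begin{proof}
Convexity holds because $\partial_p^2D_\gamma=O(R^{-2})$. The Legendre lift of $\gamma$ lies in $|p|<R$, where $D_\gamma$ vanishes along it with its differential. This gives (1).

Along a trajectory of $H'=H-CD_\gamma$, the derivative of $|p|$ is $O(1+C)$, and $p\,\partial_pH'-H'\ge|p|^2/2-O(1+C)$. So for large $R$, the orbits of action $\le1$ stay in $|p|<R$. They are then critical points of
\[
S(\eta)=S_H(\eta)+C\int\psi(\eta(z),\gamma(z))\,dz.
\]
On $\{S\le1\}$, the norm $\|\dot\eta\|_{L^2}$ is bounded independently of $C$, and $\int\psi=O(1/C)$. Hence these loops tend to $\gamma$ uniformly as $C\to\infty$.

Join two such loops by pointwise geodesics $\eta_r$, with variation field $\xi$. The norms $\|\dot\eta_r\|_{L^2}$ are again bounded. The Lagrangian is uniformly convex in $v$, and is $|v|^2/2$ plus a function of $z$ at infinity. So, with constants $c_i>0$ independent of $C$ and norms taken in $L^2$,
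\[
\frac{d^2}{dr^2}S_H(\eta_r)\ \ge\ 2c_1\|\nabla\xi\|^2-c_2\int(1+|\dot\eta_r|^2)|\xi|^2\ \ge\ c_1\|\nabla\xi\|^2-c_3\|\xi\|^2.
\]
In the last step we used $\|\xi\|^2_{L^\infty}\le\epsilon\|\nabla\xi\|^2+c_\epsilon\|\xi\|^2$. The second term of $S$ contributes at least $C\|\xi\|^2$. For $C>c_3$, the function $S(\eta_r)$ is therefore strictly convex, so there is at most one critical point. The same estimate shows that the Hessian there is positive.
\end{proof}

\subsection{Rigidity}

The cofibre of a map of theories is a theory. The following result thus gives a criterion for such a map to be an equivalence.

\begin{proposition}\label{prop:rigid}
A theory on $\bH^c$ which vanishes on $\bS$ is zero. A theory on $\bH$ which vanishes on $\bH^c$ is zero.
\end{proposition}
\begin{proof}
Let $\cC$ be the theory. Call $(H,x)$ \emph{good} if $x$ is the only orbit of $H$ of action zero, and is nondegenerate. For a good pair and small $\epsilon$, put
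\[
\cC(H,x)=\cof(\cC(H-\epsilon)\to\cC(H+\epsilon)).
\]
This is locally constant on good pairs, and it suffices to show that it always vanishes. Indeed, a regular $H$ may be perturbed so that its orbits of negative action are nondegenerate, with distinct actions. Then $\cC(H+a)$ vanishes for $a\ll0$ by (T1), and changes only by such terms as $a$ increases to $0$.

Fix a good pair $(H,x)$. We choose a path $H_r$, $r\in[0,1]$, along which $x$ remains an orbit of action zero. For the first assertion, take $H_r=H-rCD_\gamma$, where $\gamma$ is the projection of $x$. By Lemma \ref{lem:below}, $H_1+\epsilon$ is simple, and $H_1-\epsilon$ has no orbit of action $\le0$. For the second assertion, take $H_r=H+r\phi_x$, so that $H_1$ is convex. In both cases $\cC(H_1\pm\epsilon)=0$, and this persists under small perturbations.

We perturb the path by compactly supported functions whose $1$-jets vanish along $x$. First we vary the $2$-jets and $3$-jets along $x$. Elements of the kernel of the Hessian of the action solve a linear ODE, so a basis of the kernel is linearly independent at each time $z$. These variations therefore induce arbitrary quadratic and cubic forms on the kernel. So we may assume that $x$ is nondegenerate except at finitely many $r$. At those, the kernel is a line, the eigenvalue crosses zero transversally, and the cubic term is nonzero. By the normal form \eqref{eq:cusp} below, no other orbit of action zero enters a fixed neighborhood of $x$.

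Next we perturb away from $x$. Distinct orbits have disjoint graphs, so parametric transversality applies to the other orbits. We may thus assume that they have action zero only at finitely many further values of $r$, one at a time. There they are nondegenerate, and their action crosses zero transversally. Now $(H_r,x)$ is good for all but finitely many $r$. It remains to show that the vanishing of $\cC(H_r,x)$ is preserved at each exceptional value $r_0$.

Suppose a second orbit $x_2$ has action zero at $r_0$. Take $x_1=x$ in (T3). On the two sides of $r_0$, the pair $(H_r,x)$ is joined through good pairs, by a linear path, to $(H_{r_0}\pm\delta\rho_2,x)$. The complexes of these two pairs are the cofibres of two parallel sides of the square in (T3). So they are equivalent.

Suppose instead that $x$ degenerates at $r_0$. Add a parameter $\alpha$, which perturbs the $1$-jet along $x$. By Lyapunov--Schmidt reduction, the orbits of action near zero are the critical points of a function of one variable, to leading order
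\begin{equation}\label{eq:cusp}
w\mapsto\alpha w+(r-r_0)w^2+w^3,
\end{equation}
after rescaling the variables. Its nondegenerate critical points form two connected families, the local minima and the local maxima. Each gives good pairs, after adding a constant to the Hamiltonian. Write $\cC_{\min}$ and $\cC_{\max}$ for the corresponding complexes. The pair $(H_r,x)$ lies in one family for $r<r_0$, and in the other for $r>r_0$.

For a fixed small $\epsilon$, the cofibre of $\cC(H'-\epsilon)\to\cC(H'+\epsilon)$ is independent of $H'$ near $H_{r_0}$. It vanishes, by (T2), at parameters where \eqref{eq:cusp} has no critical points. At parameters where there are two, it is an extension of $\cC_{\max}$ by $\cC_{\min}$. Hence $\cC_{\max}\simeq\cC_{\min}[1]$.
\end{proof}

\begin{remark}
This imitates the fact that the microlocal type of a sheaf is constant along a connected Legendrian \cite[\S 7.5]{KS}. Axiom (T3) is the condition which \cite{STZ} impose at a crossing of a front.
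\end{remark}

\section{Convex Hamiltonians and the loop space}\label{sec:loops}

For $H\in\bH^c$, put $\Lambda_H=\{S_H<0\}\subseteq\cL M$ and $\cV(H)=C_*(\Lambda_H;\Bbbk)$. Rotation of loops makes these functors on $\bH^c$.

Let us recall the method of broken trajectories; see e.g.\ \cite[Ch.~4]{Maz}. Fix a compact family of convex Hamiltonians and a large number $E$. For large $N$, the trajectories over $[i/N,(i+1)/N]$ of action less than $E$ have length $O(N^{-1/2})$, and are the unique minimizers between their endpoints. The minimal action $s_i(q,q')$ is bounded below by $-O(1/N)$, and is smooth where it is less than $E$. The function
\[
\Sigma_H(q_0,\dots,q_{N-1})=\sum_{i\in\ZZ/N}s_i(q_i,q_{i+1})
\]
is smooth on $\{\Sigma_H\le1\}$. Its critical points there correspond to the orbits, with the same action and nullity. Evaluation at the times $i/N$ is a weak equivalence $\Lambda_H\to\{\Sigma_H<0\}$, compatible with the inclusions for $H\le H'$.

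It follows from finite-dimensional Morse theory that $\cV$ is a theory. In (T3), the four spaces arise from the smallest by attaching neither, one, or both of two disjoint cells. If $H$ is simple, then $\{\Sigma_H\le0\}$ is a disk, and $\Lambda_H$ is weakly contractible.

\begin{lemma}\label{lem:lan}
The functor $\cV$ is the left Kan extension of the constant functor $\Bbbk$ along $\bS\subseteq\bH^c$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:cofinal}, it suffices to show that $\Lambda_H$ is the homotopy colimit of the $\Lambda_{H'}$, over simple $H'<H$. By van Kampen, we must show for $\gamma\in\Lambda_H$ that the poset
\[
P=\{H'\text{ simple}\mid H'<H,\ S_{H'}(\gamma)<0\}
\]
is weakly contractible. Let $Q\supseteq P$ be defined in the same way, with `convex' in place of `simple'.

The Legendre transform identifies $Q$ with a nonempty convex set of Lagrangians, which we give the uniform topology. For $L'\in Q$, the set $\{L''\in Q\mid L''<L'\}$ is open, convex and nonempty. For each $L''$, the poset of $L'>L''$ is cofiltered. By van Kampen, the nerve of $Q$ is equivalent to the space $Q$, and so is contractible.

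On any finite subposet of $Q$, consider the order-preserving map $\sigma(H')=H'-CD_\gamma-\epsilon$. By Lemma \ref{lem:below}, it takes values in $P$ for suitable $C,R,\epsilon$. Also $\sigma(H')<H'$. A sphere in the nerve of $P$ is thus homotopic to its image under $\sigma$. That image bounds the image under $\sigma$ of a disk in the nerve of $Q$.
\end{proof}

\begin{lemma}\label{lem:const}
The restriction of a normalized theory $\cF$ to $\bS$ is the constant functor $\Bbbk$.
\end{lemma}
\begin{proof}
Choose generators of $\cF(H)\simeq\Bbbk$, for simple $H$, which are preserved by parallel transport along paths of simple Hamiltonians. The values of $\cF|_{\bS}$ are discrete modules, so we need only show that each morphism preserves the generators. This property is constant along paths of morphisms in $\bS$. Rotating the target, we may therefore assume $\theta=0$.

First let $H$ be simple and $\gamma\in\Lambda_H$. We claim that $\cF(H-CD_\gamma)\to\cF(H)$ preserves the generators for large $C$ and $R$. By Lemma \ref{lem:below}, the source stays simple as $\gamma$ moves along a path in $\Lambda_H$. So we may assume that $\gamma$ minimizes $S_H$, say with value $m<0$. For $0\le c\le C$, we have $S_{H-cD_\gamma}\ge S_H$, with equality at $\gamma$. Thus $\gamma$ is the unique minimizer of each of these functionals, and is nondegenerate. By compactness, there is $\epsilon\in(0,-m)$ such that no other orbit of any $H-cD_\gamma$ has action $\le m+\epsilon$.

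Now subtract a constant from both Hamiltonians, letting it increase from $0$ to $-m-\epsilon$. Both stay simple. At the end, the whole segment between them is simple, so the map is a parallel transport. This proves the claim.

For simple $H<H'$, choose $\gamma\in\Lambda_H$. By Lemma \ref{lem:below}, the segment from $H-CD_\gamma$ to $H'-CD_\gamma$ is simple. So three sides of the commutative square on $H-CD_\gamma$, $H'-CD_\gamma$, $H$, $H'$ preserve the generators. Hence so does the fourth.
\end{proof}

\begin{proposition}\label{prop:convex}
Every normalized theory is equivalent to $\cV$ on $\bH^c$.
\end{proposition}
\begin{proof}
Lemmas \ref{lem:lan} and \ref{lem:const} give a map $\cV\to\cF|_{\bH^c}$ which is an equivalence on $\bS$. Apply Proposition \ref{prop:rigid} to its cofibre.
\end{proof}

\section{Trace of a sheaf quantization}\label{sec:sheaves}

We write $t$ for the coordinate on the extra factor $\RR$, and $\tau$ for its dual. Let us collect what we need from \cite[\S\S 3--6]{KSZ} and \cite{GKS}.

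The category $\sT\subseteq\Sh(\RR)$ consists of the sheaves with microsupport in $\tau\ge0$ and with $\Gamma_c(\RR;F)=0$. Write $F^\vee=\mathscr{H}om(F,\Bbbk)$. For $F\in\sT$, Verdier duality gives
\begin{equation}\label{eq:dual}
\Gamma((a,b);F^\vee)=\Hom(F_a,\Bbbk)\quad(-\infty<a<b\le\infty),\qquad \Gamma(\RR;F^\vee)=0.
\end{equation}
We have $\sT(T^*M)=\Sh(M;\sT)$. The trace of the endofunctor with kernel $K$ is obtained by restricting $K$ to the diagonal and pushing forward along $M$.

Suppose $H=\mu|p|+c(z)$ outside a compact set. Then $\tau H(z,q,p/\tau)$ extends from $\tau>0$ to a smooth homogeneous function off the zero section of $T^*(M\times\RR)$. So \cite[Thm.~3.7, Rem.~3.9]{GKS} quantizes the flow, also in families, and uniquely given the identity at time $0$. We write $\cK_H$ for the resulting invertible kernel on $\sT(T^*M)$ at time $1$. There are continuation maps $\cK_H\to\cK_{H'}$ for $H\le H'$, and adding a constant to $H$ translates $t$.

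In $\tau>0$, the microsupport of $\cK_H^{-1}$ is the cone over the graph of the flow, lifted by setting $t$ equal to the action of the trajectory. The kernel vanishes for $t\ll0$. Nonzero covectors with $\tau=0$ occur only where $t$ is at least the action of the trajectories at infinity.

Finally, for open $V\subseteq T^*M$ there is a fibre sequence $P_V\to1\to Q_V$ of projectors, with $P_V$ projecting to $\sT(V)$. The wrapping formula \cite{Kuo}, \cite[\S 6.2]{KSZ} states that
\begin{equation}\label{eq:wrap}
Q_V=\varinjlim_f\cK_f,\qquad\text{and}\qquad \cK_f\circ Q_V\simeq Q_V\simeq Q_V\circ\cK_f
\end{equation}
via continuation maps, where $f\ge0$ ranges over functions compactly supported in $V$.

\subsection{The trace in families}

By a \emph{family} over a manifold $B$, we now mean a principal $S^1$-bundle $E\to B$ and a function on $E\times T^*M$ which in local trivializations is a family in $\cH$.

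\begin{proposition}\label{prop:family}
To each family is associated a sheaf $\KK$ on $B\times\RR$, coherently with pullback. It vanishes for $t\ll0$, locally on $B$, and its nonzero microsupport is contained in
\begin{equation}\label{eq:ss}
\{(b,t;\ \tau(dt+\ell_x(d_bH)))\mid \tau>0,\ x\text{ an orbit of }H_b,\ t=\cA_{H_b}(x)\}.
\end{equation}
\end{proposition}
\begin{proof}
First suppose the Hamiltonians are instead linear at infinity. Let $O\subseteq B$ be open and contractible, and let $\widetilde E\cong O\times\RR$ be a universal cover of $E|_O$. Place an object of $\Sh(O\times M;\sT)$ along a section of $\widetilde E$, and propagate it along the fibres by the quantization of the flow. The resulting objects form a full subcategory of $\Sh(\widetilde E\times M;\sT)$. By uniqueness of quantization, it does not depend on the section, and restriction to any section identifies it with $\Sh(O\times M;\sT)$.

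The groupoid of universal covers of $E|_O$ is a circle. We have defined on it a local system of dualizable $\Sh(O;\sT)$-modules, whose monodromy in one direction is $\cK_H^{-1}$. By \cite[Thm.~2.14]{HSS}, the trace of the monodromy is defined without a base point on the circle. It is natural under base change, and under morphisms admitting continuous linear right adjoints. So these traces glue to a sheaf on $B\times\RR$, compatibly with pullback.

For $H\in\cH$, replace the term $|p|^2/2$ by a convex function of $|p|$ which agrees with it for $|p|\le R$ and is affine for $|p|\ge R+1$. The trajectories in $|p|\ge R$ have action at least $R^2/2-O(1)$. Below this value of $t$, the nonzero microsupport of the kernel has $\tau>0$. Restriction to the diagonal is then non-characteristic, and \cite[Props.~5.4.4, 5.4.13]{KS} give the bound \eqref{eq:ss}. Regard $R$ as one more parameter. The same bound shows that, on any range $t<a$, the sheaf is independent of $R$ once $R$ is large. This defines $\KK$.
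\end{proof}

For a single $H\in\cH$, we write $\Tr(\cK_H^{-1})$ for this sheaf, the truncation being understood.

\begin{remark}\label{rem:action}
For a constant local system of categories, the construction gives the local system on $B$ associated to $E$ and to the circle action on the trace of the identity. Indeed, this is how \cite{HSS} define that action. Reversing the direction of rotation only replaces $u$ by $-u$; we fix the direction on the trace to match that on loops.
\end{remark}

Put $\DD=\KK^\vee|_{t=0}$. Since $\tau\ne0$ in \eqref{eq:ss}, all pullbacks in $B$ are non-characteristic for $\KK$. So $\DD$ is also compatible with pullback. The microsupport of $\KK^\vee$ is bounded by the antipode of \eqref{eq:ss}. For regular $H$, the stalk $\DD_H$ is $\Hom(\Tr(\cK_H^{-1})_0,\Bbbk)$.

\subsection{The sheaf-theoretic theory}

By a polytope we mean a compact convex polytope. For $W\subseteq\cH$, let $\Gamma(W)$ be the limit of $\Gamma(Y;\DD)$ over all smooth families $Y\to W$ parametrized by polytopes. Define
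\[
\cG(H)=\Gamma(\cH_{\ge H}),\qquad\text{where }\cH_{\ge H}=\{H'\in\cH\mid H'\ge H\}.
\]
A smooth simplex in $\Map(H,H')$ gives, by rotation, a map $\Delta^k\times\cH_{\ge H'}\to\cH_{\ge H}$. By Proposition \ref{prop:family}, the pullback of $\DD$ along it is identified with the pullback from the second factor, compatibly with composition. Sections are unchanged by taking the product with $\Delta^k$. So $\cG$ is a functor on $\bH$.

\begin{lemma}\label{lem:eval}
For every $H\in\cH$, evaluation $\Gamma(\cH_{\ge H})\to\DD_H$ is an equivalence.
\end{lemma}
\begin{proof}
Pull back along the contraction $[0,1]\times\cH_{\ge H}\to\cH_{\ge H}$ given by $(s,H')\mapsto H+s(H'-H)$. By \eqref{eq:ss}, the $ds$-component of the microsupport is $\le0$. So the sections over the product agree with those over $s=0$, where the sheaf is constant with stalk $\DD_H$. Restriction to $s=1$ now provides an inverse to evaluation.
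\end{proof}

The same argument applies on any convex set of Hamiltonians containing $H$. It identifies the maps of $\cG$ with the usual continuation maps. The next lemma is a sheaf-theoretic relative of the Mayer--Vietoris property of \cite{Var}.

\begin{lemma}\label{lem:square}
Let $G$ be a sheaf near $[0,1]^2$ whose microsupport satisfies $\zeta_1,\zeta_2\le0$ and $\zeta_1\zeta_2=0$. Then the square of continuation maps between its stalks at the four corners is cartesian. The same holds if $\zeta_1,\zeta_2\ge0$ and $\zeta_1\zeta_2=0$.
\end{lemma}
\begin{proof}
The four stalks are the sections over the square, over the edges $s_1=1$ and $s_2=1$, and over the vertex $(1,1)$. Put $\varrho=(1-s_1)(1-s_2)$ and $G'=G\otimes\Bbbk_{[0,1]^2}$. We must show that $\Gamma(G')\to\Gamma(\{\varrho=0\};G')$ is an equivalence.

On $[0,1)^2$, both components of $d\varrho$ are negative. There the microsupport of $G'$ lies in $ss(G)\,\widehat+\,\{\zeta_1,\zeta_2\ge0\}$ \cite[Cor.~6.4.5]{KS}, which contains no such covector. By the microlocal Morse lemma \cite[Cor.~5.4.19]{KS}, $\Gamma(\{\varrho<r\};G')$ is independent of $r>0$. Let $r\to0$. The last assertion follows by reflecting the square.
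\end{proof}

\begin{proposition}\label{prop:Gtheory}
The functor $\cG$ is a normalized theory.
\end{proposition}
\begin{proof}
Axioms (T1) and (T2) follow from Proposition \ref{prop:family}. In (T3), the only orbits of $H+s_1\rho_1+s_2\rho_2$ with action near zero are $x_1$ and $x_2$. Since $\ell_{x_i}(\rho_j)=\delta_{ij}$, Lemma \ref{lem:square} applies.

For the normalization, fix a compact family of convex Hamiltonians. Choose $E$ and $N$ as in \S\ref{sec:loops}, and then truncate at a large radius. Consider the inverse kernel for the time interval $[i/N,(i+1)/N]$. In the region $t<E$, its nonzero microsupport lies in the positive conormal to the graph $t=s_i(q,q')$. It vanishes for $t\ll0$. So in this region it is a locally constant sheaf on $\{t\ge s_i\}$, extended by zero.

To identify this sheaf, apply the kernel to $\Bbbk_{M\times[0,\infty)}$. During the isotopy, the nonzero microsupport of the result stays in $|t|\le O(1/N)$. So the result is canonically the constant sheaf $\Bbbk$ for larger $t$. The sets $\{q'\mid s_i(q,q')\le t\}$ are disks, since $s_i(q,\cdot)$ has only one critical point below $E$, a nondegenerate minimum. Hence our locally constant sheaf is canonically $\Bbbk$.

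Each of the $N$ kernels is supported in $t\ge-O(1/N)$. So for large $E$, only these regions contribute to their composition at $t=0$. It follows that $\KK|_{t=0}$ is the pushforward to the parameter space of the constant sheaf on $\{\Sigma_H\le0\}$. For simple Hamiltonians the fibres are disks, so this pushforward is the constant sheaf $\Bbbk$.
\end{proof}

\subsection{Approximation by convex Hamiltonians}

\begin{proposition}\label{prop:ran}
The theory $\cG$ is the right Kan extension of its restriction to $\bH^c$.
\end{proposition}
\begin{proof}
Fix a regular $H$, and let $W(H)$ be the set of all convex Hamiltonians $H'>H$. It is a convex subset of $\cH$. Call a polytope $Y\subseteq W(H)$ \emph{tight} if there is no triple $(s,H',x)$ such that $s\in(0,1]$, the loop $x$ is an orbit of $H+s(H'-H)$ of action zero, and $H'\in Y$ minimizes $\ell_x$ on $Y$.

\emph{Step 1: if $Y$ is tight, then $\cG(H)\to\Gamma(Y;\DD)$ is an equivalence.} Let $A$ be the affine span of $Y$. The family $H+s(H'-H)$ gives a sheaf $\KK^\vee$ on $\RR_s\times A\times\RR_t$. Tensor it with $\Bbbk_Y$ and push forward to $\RR_s\times\RR_t$. The tensor product is non-characteristic, because $\tau\ne0$ in \eqref{eq:ss}. The microsupport of $\Bbbk_Y$ at $H'$ consists of the covectors which are nonnegative on $Y-H'$.

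A nonzero covector in the microsupport of the pushforward over $(s,0)$ therefore requires an orbit $x$ of action zero with $s\,\ell_x(Y-H')\ge0$. For $0<s\le1$ this is excluded by tightness, and for $s=0$ by regularity. So the pushforward is locally constant along $[0,1]\times\{0\}$.

Let $\widehat Y$ be the convex hull of $H$ and $Y$. The map $[0,1]\times Y\to\widehat Y$ is proper with contractible fibres. Hence both restrictions $\DD_H\leftarrow\Gamma(\widehat Y;\DD)\to\Gamma(Y;\DD)$ are equivalences. We conclude by Lemma \ref{lem:eval}.

\emph{Step 2: every polytope $Y_0\subseteq W(H)$ lies in a tight one.} Consider the convex hull of $Y_0$ and all the $H+\phi_y+\delta$, where $y$ is a smooth loop and $0<\delta\le1$. Its elements have the form $H+D$, with $D\ge0$. By Lemma \ref{lem:above}, the functions $D(z,\cdot)$ are uniformly bounded in $C^2$, and are constant outside a fixed compact set. Thus $|dD|^2\le cD$ for a uniform constant $c$. Also, the orbits of action zero of all the $H+sD$, for $s\in[0,1]$, lie in a set $X$ of loops which is compact in $C^0$.

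Given $\delta$, choose finitely many smooth loops $y_j$ such that each $x\in X$ has $\ell_x(\phi_{y_j})<\delta$ for some $j$. Let $Y_\delta$ be the convex hull of $Y_0$ and the $H+\phi_{y_j}+\delta$. If $Y_\delta$ is not tight, we get an orbit $x_\delta$ of some $H+s_\delta D_\delta$, of action zero, with $\ell_{x_\delta}(D_\delta)<2\delta$. Then $dD_\delta$ along $x_\delta$ has $L^2$-norm $O(\sqrt\delta)$. If this happened for arbitrarily small $\delta$, a subsequence of the $x_\delta$ would converge in $W^{1,2}$ to an orbit of $H$ of action zero. But $H$ is regular.

\emph{Step 3.} By the first two steps, $\cG(H)\simeq\varprojlim_{Y\subseteq W(H)}\Gamma(Y;\DD)$. Apply this also to a regular $H'\in W(H)$. The set $Y\cap W(H')$ is open in $Y$ and is exhausted by polytopes, so
\[
\cG(H')\simeq\varprojlim_{Y\subseteq W(H)}\Gamma(Y\cap W(H');\DD).
\]
For each $H''\in Y$, the poset of regular $H'\in W(H)$ with $H'<H''$ is filtered. Checking on stalks, we get $\varinjlim_{H'}\Bbbk_{Y\cap W(H')}=\Bbbk_Y$. Exchanging the limits over $H'$ and $Y$ now gives $\varprojlim_{H'}\cG(H')\simeq\cG(H)$. By Lemma \ref{lem:cofinal}, this is the assertion.
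\end{proof}

\begin{theorem}\label{thm:unique}
Every normalized theory $\cF$ on $\bH$ is equivalent to $\cG$, and so to the right Kan extension of $\cV$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:convex}, we have $\cF|_{\bH^c}\simeq\cV\simeq\cG|_{\bH^c}$. By Proposition \ref{prop:ran}, this extends to a map $\cF\to\cG$. Its cofibre vanishes by Proposition \ref{prop:rigid}.
\end{proof}

\section{Comparison to Floer theory}

\subsection{Recollections on Floer complexes}\label{sec:floer}

We use compatible almost complex structures of contact type at infinity, and the sign for which action decreases along Floer cylinders. All our Hamiltonians have the same radial vector field at infinity. Exactness and the maximum principle thus give compactness for the moduli spaces below.

For a nondegenerate orbit $x$, let $A_x$ be the Hessian of the action. Let $\mathsf D_x=\partial_s+A_x$ act on sections over $[0,\infty)\times S^1$ which are tangent to the cotangent fibres at $s=0$. We give $x$ the degree $-\operatorname{ind}\mathsf D_x$, and use the orientation line of $\mathsf D_x$ as its generator. Glue $\mathsf D_x$ to the linearized operator of a cylinder from $x$ to $y$, and slide the boundary along the cylinder. This deforms the glued operator to $\mathsf D_y$, and so gives coherent orientations, invariant under rotation. For spin $M$ these are the usual orientations, and the degree is the Conley--Zehnder index \cite{AS,Ab}.

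Consider first the regular Hamiltonians whose orbits of negative action are nondegenerate. A $k$-simplex in the coherent nerve of their category consists of $H_0,\dots,H_k$, with compatible smooth maps from cubes to the spaces $\Map(H_i,H_j)$. Over each point $\theta$ of a cube, choose an increasing homotopy from $\theta H_i$ to $H_j$, and a homotopy of almost complex structures. These are required to break along the faces as prescribed by composition. The spaces of choices are contractible and generic choices achieve transversality, so we may choose inductively in $k$.

Counting rigid solutions gives a functor $CF^{<0}$ to complexes. This is the standard package of continuation maps and higher homotopies; see \cite[\S 10]{Par}, \cite[\S 3]{Var} and \cite{AGV}. We extend it to $\bH$ by left Kan extension, which by Lemma \ref{lem:cofinal} is approximation from below. We put $CF^{<b}(H)=CF^{<0}(H+b)$.

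For autonomous $H$ we obtain a circle action, that is, a local system on $\CP^\infty$. The Morse complex of $\CP^N$ with coefficients in it counts Floer cylinders coupled to gradient lines. This is the definition of equivariant Floer homology in \cite{BO,GH}. Autonomous Hamiltonians are cofinal in \eqref{eq:SC}, and give the circle action there.

\begin{proposition}\label{prop:floer}
The functor $CF^{<0}$ is a normalized theory.
\end{proposition}
\begin{proof}
Axioms (T1) and (T2) are immediate. For (T3), perturb $H$ away from the $x_i$ so that its orbits of negative action are nondegenerate. Fix $\epsilon>0$ such that only $x_1,x_2$ have action in $[-\epsilon,\epsilon]$. For $\delta\ll\epsilon$, the subcomplexes of action below $-\epsilon$ form a square of equivalences. The quotients are generated by neither, one, or both of the $x_i$.

A Floer or continuation cylinder between these generators has energy $O(\delta)$. By compactness it stays close to a single $x_i$ when $\delta$ is small. There the Hamiltonians differ by constants, so the cylinder is constant. The quotient square is therefore that of the inclusions into $\Bbbk x_1\oplus\Bbbk x_2$, and is cartesian.

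Now let $H$ be simple, with orbit $x$. We claim that $\mathsf D_x$ is invertible; compare \cite[\S 3]{AS}. By convexity, $A_x$ is negative on vertical vector fields. It is positive on the initial value of a nonzero decaying solution. So $\mathsf D_x$ is injective. To compute the index, deform the second variation of $S_H$ linearly, through positive forms, to $\int|\nabla\xi|^2+|\xi|^2$. For this form, $A_x$ is also positive on horizontal vector fields, and the same argument applied to the adjoint shows that the cokernel vanishes. So the index is zero.

Thus $x$ has degree zero, and its orientation line has a canonical trivialization. This varies continuously along paths of simple Hamiltonians, so the monodromy is trivial.
\end{proof}

Theorem \ref{thm:formula} now follows from Theorem \ref{thm:unique}. (The limit there may be taken over regular $H'$.)

\begin{example}\label{ex:disk}
Convex radial Hamiltonians are cofinal among those negative on $\{|p|\le\rho\}$, and their Lagrangians decrease to $\rho|v|$. By Proposition \ref{prop:convex}, we have equivariantly
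\[
SC^{<b}(\{|p|\le\rho\})\simeq C_*(\{\gamma\in\cL M\mid\rho\cdot\operatorname{length}(\gamma)<b\}).
\]
\end{example}

\begin{remark}\label{rem:liouville}
By a Liouville domain $X\subseteq T^*M$, we mean one whose Liouville form differs from $\lambda$ by an exact form. Let us recall why \eqref{eq:SC} then gives the usual invariant; see \cite{Vit}, \cite[\S 5]{CO} and \cite[\S 7]{GH}. By the maximum principle, $SC^{<b}(X)$ can be computed with Hamiltonians linear at infinity. The completion of $X$ embeds in $T^*M$, and Viterbo's staircase Hamiltonians are cofinal. Their orbits away from $X$ have arbitrarily negative action. Cylinders between the remaining orbits stay near $X$, for all the families of data involved, by the integrated maximum principle.

So for $a<0$, the quotient $SC^{<b}(X)/SC^{<a}(X)$ is the filtered complex of the completion, with its circle action. For $L>0$ outside the spectrum, the limits in \eqref{eq:SC} stabilize, as one sees by shrinking $X$ along the Liouville flow.
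\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

Let $V\subseteq T^*M$ be open, nonempty and relatively compact. Let $\cN(V)$ be the convex set of autonomous $H\in\cH$ with $H\ge0$ and $H|_V=0$. Then
\[
SC^{<b}(\overline V)=\varinjlim_{H\in\cN(V)}CF^{<b}(H).
\]
In what follows, these Hamiltonians are truncated at a radius which is large compared to the actions under consideration.

\begin{lemma}\label{lem:trivial}
For $H\in\cN(V)$ and $s\ge0$, the continuation map $\cK_{sH}^{-1}\circ P_V\to P_V$ is an equivalence.
\end{lemma}
\begin{proof}
Let $f\ge0$ be compactly supported in $V$. Then $H$ and $f$ commute, and $Hf=0$. So the microsupport of the two-parameter family $\cK_{s_1H+s_2f}^{-1}$ satisfies $\zeta_1,\zeta_2\ge0$ and $\zeta_1\zeta_2=0$. This condition survives restriction to a point of $M^2\times\RR$ \cite[Cor.~6.4.4]{KS}. By Lemma \ref{lem:square},
\[
\cof(\cK_{sH}^{-1}\to1)\circ\cof(1\to\cK_f)=0.
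\]
Take the colimit over $f$, using \eqref{eq:wrap}.
\end{proof}

Consider a family with values in $\cN(V)$. By the lemma, objects in the image of $P_V$ are constant under propagation along the fibres of $\widetilde E$. So the constant local system with fibre $\sT(V)$ maps to the local system of categories in Proposition \ref{prop:family}. This map has a continuous linear right adjoint, given by the quotient functor. Taking traces and using Remark \ref{rem:action}, we get an equivariant map
\[
\Tr(1_{\sT(V)})\to\KK
\]
of sheaves over $\cN(V)\times\RR$, compatible with inclusions of $V$. Its cofibre at $H$ is $\Tr(\cK_H^{-1}\circ Q_V)$.

Dualize this map. By \eqref{eq:dual}, the stalk of $\Tr(1_{\sT(V)})^\vee$ at $b$ is $C_{<b}(V):=\varinjlim_{b'<b}C_{b'}(V)$. By Theorem \ref{thm:unique} and Lemma \ref{lem:eval}, the stalk of $\KK^\vee$ at $(H,b)$ is $CF^{<b}(H)$, equivariantly. The description of continuation maps by sections over $\{H'\ge H\}$ is compatible with maps of sheaves, and with restriction to convex subsets. We therefore obtain equivariant maps $CF^{<b}(H)\to C_{<b}(V)$, natural in $H$, $V$ and $b$. Passing to the colimit, we get for $a<b$ a map
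\begin{equation}\label{eq:map}
SC^{<b}(\overline V)/SC^{<a}(\overline V)\longrightarrow C_{<b}(V)/C_{<a}(V).
\end{equation}
Write $Z(V)$ for its fibre.

\begin{lemma}\label{lem:prozero}
If $\overline{V'}\subseteq V$, then $Z(V)\to Z(V')$ is zero on homology.
\end{lemma}
\begin{proof}
Let $Z(V,H)$ be the cofibre of the map between the stalks at $a$ and $b$ of $\Tr(\cK_H^{-1}\circ Q_V)^\vee$. Then $Z(V)$ is the filtered colimit of the $Z(V,H)$, over $H\in\cN(V)$.

Fix such an $H$, and a constant $c>b-a$. Choose $f:T^*M\to[0,1]$, compactly supported in $V$ and equal to $1$ on $V'$. Put $H'=H+c(1-f)$. Then $H'\in\cN(V')$, and $H\le H'\le H+c$. The map $Z(V,H)\to Z(V',H')$ factors through $Z(V,H')$.

Since $H+c=H'+cf$, and $f$ commutes with $H'$, \eqref{eq:wrap} shows that $Z(V,H')\to Z(V,H+c)$ is an equivalence. But $Z(V,H)\to Z(V,H+c)$ is the map which translates the action window by $c$. It vanishes, because $c$ exceeds the length of the window. So $Z(V,H)\to Z(V',H')$ vanishes too.
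\end{proof}

Now let $U$ be any nonempty open set; for $U=\varnothing$ both sides are zero. Take the limit of \eqref{eq:map} over all $V$ relatively compact in $U$. By Lemma \ref{lem:prozero} and the Milnor sequence for an exhaustion of $U$, the limit is an equivalence. Then take the limit as $a\to-\infty$ and $b\downarrow L$. The left side becomes $SC_L(U)$.

On the right side, \eqref{eq:dual} gives $\varprojlim_{b\downarrow L}C_{<b}(V)=C_L(V)$ and $\varprojlim_{a\to-\infty}C_{<a}(V)=0$. Also $P_U=\varinjlim_VP_V$ by \eqref{eq:wrap}, so $\varprojlim_VC_L(V)=C_L(U)$. We obtain an equivariant equivalence $SC_L(U)\simeq C_L(U)$, natural in $U$ and $L$.

Finally, let $M$ be oriented and $L\ge0$. On both sides, the unit for $U$ is restricted from the unit for $T^*M$. We have $C_L(T^*M)=C_*(M)$ with the trivial action; compare Example \ref{ex:disk}. Both units generate $H_n(C_*(M)^{hS^1})=H_n(M)\cong\Bbbk$. Multiplying the equivalence by one invertible scalar makes them agree for all $U$ and $L$. \qed

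\section{Capacities}

In this section $\Bbbk=\QQ$.

\begin{proof}[Proof of Corollary \ref{cor:cap}]
Taking homotopy fixed points in Theorem \ref{thm:main}, and using Remark \ref{rem:liouville}, gives the conjecture of Li and Zhang. They show that it implies $\widehat c_k=c_k^{GH}$ \cite[\S 1.2.1]{LZ2}.

Let us derive the formula directly. Put $X=\overline U$, and $C=SC_L(U)$ for $L>0$ outside the spectrum. This complex is bounded. With the equivariant differential, $C^{hS^1}=C[[u]]$ and $C_{hS^1}=C((u))/uC[[u]]$. For small $L$, it is the complex of chains on $(X,\partial X)$, shifted by $n$, with trivial action.

By definition \cite{GH}, $c_k^{GH}(X)$ is the infimum of those $L$ for which some class in positive equivariant homology below $L$ has boundary $\beta\in H_*(X,\partial X)\otimes H_*(BS^1)$ with $u^{k-1}\beta=[X]\otimes[\mathrm{pt}]$. We may take $\beta$ homogeneous. For degree reasons it is then $[X]\otimes[\CP^{k-1}]=u^{1-k}\eta$. By the long exact sequence,
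\begin{equation}\label{eq:GH}
c_k^{GH}(X)=\inf\{L\mid u^{1-k}\eta_L=0\text{ in }H_*(C_{hS^1})\}.
\end{equation}
This vanishing means that $u^{1-k}\eta_L\in H_*(C((u)))=A_L[u^{-1}]$ lies in the image of $uA_L$. Equivalently, $\eta_L\in u^kA_L$ modulo $u$-torsion.
\end{proof}

The idea of Theorem \ref{thm:example} is as follows. The domain $U_\epsilon$ contains a Whitney sphere of fixed size, which keeps $\overline c_k$ large. It also embeds in the disk bundle of a long thin sphere, where short loops suffice to kill the unit equivariantly. The latter is a quantitative instance of the dilations of \cite{SS,Zhou}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
The function defining $U_\epsilon$ is smooth, homogeneous of degree four, and positive away from the origin. So $U_\epsilon$ is a smooth star-shaped domain.

For the lower bound, we use $\overline c_k(U)\ge\overline c_1(U)=e(P_U)$ \cite{Zh}. Here $e(F)$ is the infimum of those $c$ for which the natural map from $F$ to its translate by $c$ vanishes. Put $h(q)=\frac13(1-|q|^2)^{3/2}$, and let $F$ be the constant sheaf on $\{|q|<1,\ -h(q)\le t<h(q)\}$. Restricting to $q=0$, and comparing supports, we find $e(F)=2/3$. The reduced microsupport of $F$ is the Whitney sphere $\{p=\pm dh\}$. On it $q\wedge p=0$ and $|q|^2+|p|^2\le2$, so it lies in $U_\epsilon$.

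Choose $f$ compactly supported in $U_\epsilon$, with $0\le f\le1$ and $f=1$ near this sphere. The continuation maps $F\to\cK_f\circ F\to\cK_1\circ F$ compose to the translation map by $1$, which is zero. The second is an equivalence, since $1-f$ vanishes near the microsupport \cite[\S 5.5]{KSZ}. The first becomes an equivalence after applying $Q_{U_\epsilon}$, by \eqref{eq:wrap}. Hence $Q_{U_\epsilon}\circ F=0$ and $P_{U_\epsilon}\circ F=F$. It follows that $e(P_{U_\epsilon})\ge e(F)=2/3$.

For the upper bound, choose a smooth metric $dr^2+a(r)^2g_{S^{n-1}}$ on $S^n$, where $0\le r\le4$. We require $a\le2\epsilon$ everywhere, $a(r)=r$ for $r\le\epsilon$, and $a\ge\epsilon$ for $\epsilon\le r\le3$. Identify $\{r<3\}$ with a ball in $\RR^n$. The squared norm of a covector is then $p_r^2+|q\wedge p|^2/a(r)^2$. On $\overline U_\epsilon$ we have $|q|,|p|\le2$ and $|q\wedge p|\le\epsilon$, so this is at most $5$. Thus $\overline U_\epsilon$ lies inside the disk bundle of radius $3$.

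Restriction preserves units. By \eqref{eq:GH} and Example \ref{ex:disk}, it suffices to show that the class $[S^n]\otimes[\CP^{k-1}]$ of constant loops dies in the equivariant homology of the loops of length $O(\epsilon)$.

The round sphere $S^{n-1}$ is simply connected. By Goodwillie's theorem \cite{Goo}, every class in $H^*_{S^1}(\cL S^{n-1},\mathrm{pt};\QQ)$ is killed by a power of $u$. Such a class restricts to zero on the constant loops, whose equivariant cohomology is torsion free. Dually, $[S^{n-1}]\otimes[\CP^{k-1}]$ vanishes in $H_*^{S^1}(\cL S^{n-1},\mathrm{pt})$. So it already vanishes in $H_*^{S^1}(Y_k,\mathrm{pt})$, where $Y_k$ is the space of loops of length less than some constant $l_k$.

The map $(r,\gamma)\mapsto(z\mapsto(r,\gamma(z)))$ is an equivariant map from the unreduced suspension of $Y_k$ to the loops in $S^n$ of length less than $2\epsilon l_k$. On constant loops, it is the homeomorphism $\Sigma S^{n-1}\cong S^n$. The class $[S^n]\otimes[\CP^{k-1}]$ is the image of the suspension of $[S^{n-1}]\otimes[\CP^{k-1}]$, and so vanishes. Hence $c_k^{GH}(\overline U_\epsilon)\le6l_k\epsilon$.
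\end{proof}

\begin{remark}
The capacity $\overline c_1$ is the symplectic cohomology capacity \cite[Cor.~1.3]{KSZ}. So on star-shaped domains of dimension at least six, its ratio to $c_1^{GH}$ is unbounded.
\end{remark}

\end{document}
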